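\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{Definition}{Definition}
\theoremstyle{definition}
\newtheorem{Remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\G{\mathcal{G}}
\def\F{\mathcal{F}}
\def\Pr{\operatorname{\mathbb{P}}}
\def\E{\operatorname{\mathbb{E}}}
\def\eps{\varepsilon}
\def\dvec{\boldsymbol{d}}
\def\pvec{\boldsymbol{p}}
\def\xvec{\boldsymbol{x}}
\def\one{\boldsymbol{1}}
\def\norm#1{\lVert#1\rVert}
\let\leq=\leqslant
\let\geq=\geqslant

\title{Kim--Vu sandwiching holds inside every expander}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The sandwich conjecture of Kim and Vu, proved by Behague, Il'kovi\v{c} and Montgomery, places a random $d$-factor of the complete graph between two binomial random graphs of asymptotically the same density when $d\gg\log n$. We prove that the complete graph can be replaced by any $D$-regular graph with spectral gap $\gamma$, provided that $\gamma\min\{d,D-d\}\gg\log n$. For expanders, including the complete graph, the difference between the two densities has optimal order. We also treat irregular degrees, and all edge-transitive regular graphs when $\min\{d,D-d\}\gg\log^7 n$. In an arbitrary graph with arbitrary prescribed degrees, we obtain a sandwich outside a set of edges of total variance $n\log^{O(1)}n$.
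\end{abstract}

\section{Introduction}

A graph $H$ on $n$ vertices, called the \emph{host}, carries two basic models of random spanning subgraph. In the binomial model $\G(H,p)$ each edge of $H$ is kept independently with probability $p$. In the model $\F(H,\dvec)$ one chooses uniformly a $\dvec$-factor of $H$, that is, a spanning subgraph with degree sequence $\dvec$. We write $\F(H,d)$ if all the degrees equal $d$. For $H=K_n$ these are the binomial random graph and the random graph with given degrees.

Kim and Vu~\cite{KV} conjectured that, for $d\gg\log n$, the random regular graph $\F(K_n,d)$ can be coupled so as to lie between $\G(K_n,p_*)$ and $\G(K_n,p^*)$ with probability $1-o(1)$, where $p_*,p^*=(1+o(1))d/n$. They proved the lower containment for small $d$, and Dudek, Frieze, Ruci\'nski and \v{S}ileikis~\cite{DFRS} extended it to $d=o(n)$. Both containments were obtained for large degrees by Gao, Isaev and McKay~\cite{GIM1} and by Klimo\v{s}ov\'a, Reiher, Ruci\'nski and \v{S}ileikis~\cite{KRRS}, who worked with complete bipartite hosts. Gao, Isaev and McKay~\cite{GIM2} then reached $d\gg\log^4n$. The conjecture was settled by Behague, Il'kovi\v{c} and Montgomery~\cite{BIM}: for each fixed $\eps>0$ one can take $p_*,p^*=(1\mp\eps)d/n$ once $d\geq C(\eps)\log n$.

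Much less is known about other hosts, even for the probability of a single edge. That probability is estimated in~\cite[Theorem 1.8]{GIM2} for pseudorandom hosts when the relative density of the factor is $o(1/\log n)$, in~\cite{BIM} for certain random hosts, and in~\cite{IM} for expanding hosts of linear minimum degree. Our main contribution is a full sandwich theorem whose only assumption on the host is a spectral gap.

Let $H$ be connected, with at least three vertices, and let $\pvec=(p_e)_{e\in H}$ be positive weights. Let $1=\lambda_1>\lambda_2\geq\dots\geq\lambda_{\min}$ be the eigenvalues of the random walk which chooses edges in proportion to their weights. Put
\[
\gamma(H,\pvec):=\begin{cases}1-\lambda_2&\text{if $H$ is bipartite,}\\
1-\max\{\lambda_2,-\lambda_{\min}\}&\text{otherwise.}\end{cases}
\]
This number lies in $(0,1]$. For constant weights we denote it by $\gamma(H)$.

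\begin{theorem}\label{thm:regular}
Let $H$ be a connected $D$-regular graph on $n$ vertices which has a $d$-factor, and let $\sigma:=\min\{d,D-d\}$. If $\gamma(H)\,\sigma\gg\log n$, then there is a coupling of $G_*\sim\G(H,p_*)$, $G\sim\F(H,d)$ and $G^*\sim\G(H,p^*)$ such that $\Pr(G_*\subseteq G\subseteq G^*)=1-o(1)$ and
\[
p_*D,\ p^*D=d+O\Bigl(\sqrt{\sigma\log n}+\frac{\log n}{\gamma(H)}\Bigr)=d+o(\sigma).
\]
\end{theorem}

The host may have degree barely larger than $\log n$ and need not contain any short cycles. Whenever $\gamma(H)\geq\sqrt{(\log n)/\sigma}$, the error is $O(\sqrt{\sigma\log n})$, which is the size of the degree fluctuations in the binomial model. For $H=K_n$ this determines the order of the smallest admissible $\eps=\eps(n)$, about which a question was raised in~\cite{BIM}.

Theorem~\ref{thm:regular} is a special case of a result on irregular hosts and unequal edge probabilities. Let $\G(H,\pvec)$ keep each edge $e$ independently with probability $p_e$, and let $\G(H,\pvec\mid\dvec)$ be this model conditioned on having degree sequence $\dvec$. If the odds have the form $p_{uv}/(1-p_{uv})=w_uw_v$, in particular if $\pvec$ is constant, then $\G(H,\pvec\mid\dvec)=\F(H,\dvec)$. Write
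\[
p^{[t]}:=\frac{pe^t}{1-p+pe^t}
\]
for the result of multiplying the odds of $p$ by $e^t$. Then $p^{[t]}=p+O(|t|\,p(1-p))$ for $|t|\leq1$, and $1-p^{[t]}=(1-p)^{[-t]}$.

\begin{Definition}
A random subgraph $G$ of $H$ has an $\eps$-sandwich at $\pvec$ with failure probability $f$ if it can be coupled with $G_*\sim\G(H,\pvec^{[-\eps]})$ and $G^*\sim\G(H,\pvec^{[\eps]})$ so that $\Pr(G_*\subseteq G\subseteq G^*)\geq1-f$.
\end{Definition}

The definition is symmetric under taking complements in $H$. Since we can delete edges from $G_*$ and add edges to $G^*$ independently, it is enough for each of them to have independent edges, with probabilities at least $p_e^{[-\eps]}$ and at most $p_e^{[\eps]}$ respectively. In the statements below, $C$ and $c$ are positive absolute constants.

\begin{theorem}\label{thm:main}
Let $H$ be a connected graph with at least $3$ and at most $n$ vertices, and let $0<p_e\leq2/3$ for $e\in H$. Put
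\[
\mu_v:=\sum_{e\ni v}p_e,\qquad \delta:=\min_v\mu_v,\qquad\gamma:=\gamma(H,\pvec).
\]
Suppose that $H$ has a $\dvec$-factor, where $|d_v-\mu_v|\leq\xi\mu_v$ for all $v$. If
\begin{equation}\label{eq:hyp}
C\biggl(\sqrt{\frac{\log n}{\delta}}+\Bigl(\xi+\frac1\delta\Bigr)\frac{\log n}{\gamma}\biggr)\leq\eps\leq1,
\end{equation}
then $\G(H,\pvec\mid\dvec)$ has an $\eps$-sandwich at $\pvec$ with failure probability $e^{-c\eps^2\delta}$.
\end{theorem}

For complete hosts we deduce the following.

\begin{corollary}\label{cor:near}
Let $0<d<n-1$ and $\sigma:=\min\{d,n-1-d\}$. Let $\dvec$ be a graphical sequence with $|d_v-d|\leq\xi\sigma$ for all $v$. If $C\bigl(\xi+\sqrt{(\log n)/\sigma}\bigr)\leq\eps\leq1$, then $\F(K_n,\dvec)$ has an $\eps$-sandwich at $d/(n-1)$ with failure probability $e^{-c\eps^2\sigma}$.
\end{corollary}

Hence the near-regular sandwich conjecture \cite[Conjecture 1.4]{GIM2} holds whenever $\sigma\gg\log n$. By comparison, \cite[Theorem 1.6]{GIM2} requires $\sigma\gg\log^4n$ and $\xi\ll1/\log n$. Lower containments for irregular degree sequences in $K_n$ were obtained by Gao and Ohapkin~\cite{GO}.

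By Theorem~\ref{thm:main}, Theorem~\ref{thm:regular} remains true for degrees $d_v=d+O(1)$. In that form its hypothesis $\gamma(H)\sigma\gg\log n$ is best possible, as part (b) of the next result shows. Part (a) shows that the error $\sqrt{\sigma\log n}$ is needed in every host.

\begin{proposition}\label{prop:sharp}\leavevmode
\begin{itemize}
\item[\rm(a)] Let $H$ be $D$-regular on $n$ vertices and let $\log n\leq d\leq D/2$. If $p_*D\geq d-\frac1{30}\sqrt{d\log n}$, then $\G(H,p_*)$ has a vertex of degree greater than $d$ with probability $1-o(1)$.
\item[\rm(b)] For every $K$ there is $K'$ such that the following holds for all large integers $L$ and all integers $d$ with $K'\log L\leq d\leq L$. There are a connected $2d$-regular graph $H$ on $n\in[L,L^3]$ vertices with $\gamma(H)d\geq K\log n$, and a sequence $\dvec$ with $|d_v-d|\leq K'$, such that some edge of $H$ lies in $\F(H,\dvec)$ with probability at most $0.45$.
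\end{itemize}
\end{proposition}

Every sufficiently dense graph contains a weak expander, so Theorem~\ref{thm:main} also has consequences for hosts with no expansion at all. In general some edges must be excluded, since two edges may be forced to appear together. The next theorem bounds the total variance of the excluded edges.

\begin{theorem}\label{thm:any}
Let $H$ be any graph on $n$ vertices which has a $\dvec$-factor. Let $G\sim\F(H,\dvec)$ and $p_e:=\Pr(e\in G)$. For every $\eps\in(0,1]$ there is a set $E_0\subseteq H$ with
\[
\sum_{e\in E_0}p_e(1-p_e)\leq C\eps^{-3}n\log^{11}n
\]
such that $G\setminus E_0$ has an $\eps$-sandwich at $(p_e)_{e\in H\setminus E_0}$ with failure probability $n^{-10}$.
\end{theorem}

Symmetry removes the exceptional set.

\begin{theorem}\label{thm:transitive}
Let $H$ be an edge-transitive $D$-regular graph on $n$ vertices which has a $d$-factor, and let $\eps\in(0,1]$. If $\min\{d,D-d\}\geq C\eps^{-2}\log^7n$, then $\F(H,d)$ has an $\eps$-sandwich at $d/D$ with failure probability $n^{-10}$.
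\end{theorem}

\begin{Remark}
Two questions are left open. We expect that $\log^7n$ can be replaced by $\log n$ in Theorem~\ref{thm:transitive}, but we have not proved this. Also, Proposition~\ref{prop:sharp}(b) uses degrees $d+O(1)$, so a smaller gap may suffice for exactly regular factors.
\end{Remark}

Graphs are simple and are identified with their edge sets. We assume $n\geq3$. Asymptotics refer to $n\to\infty$, the notation $a\ll b$ means $a=o(b)$, and the constants in $O(\,)$ are absolute. Absolute values of vectors, and inequalities between vectors, are taken coordinatewise.

\subsection{Proof ideas}

The couplings in \cite{KV,DFRS,GIM1,KRRS,GIM2,BIM} build the random regular graph by adding or deleting one edge at a time, and they need conditional edge probabilities at every step. We instead start from a graph which already has the required distribution, and we run a Markov chain that preserves this distribution and forgets the initial graph.

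The chain moves a degree defect along an alternating walk. A vertex which lacks an edge adds one, the other end of that edge then deletes one, and so on. Chains of this kind were used for matchings by Jerrum and Sinclair~\cite{JS} and are known in physics as worm algorithms~\cite{PS}. Alternating walks of logarithmic length in expanders also appear in~\cite{GIM2,ENO}.

We drive the chain by independent Poisson processes, which are read only while the defect is at an end of the corresponding edge. If they were all read at exactly the same speed, then the edges would evolve independently and would converge to $\G(H,\pvec)$. We show that if the reading positions agree to within $O(\eps)$, then each edge is trapped between two processes that depend on its own Poisson points alone. This gives both sides of the sandwich at once.

What remains is to prove that the local times of the defect are nearly equal, as in the blanket time problem of Winkler and Zuckerman~\cite{WZ}. The degree constraint makes the rates into and out of each position nearly equal, \emph{whatever the current graph is}. Hence no pseudorandomness of the factor is needed. The main work, done in Section~\ref{s:walks}, is to control the changes that the walk makes to its own environment.

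\section{Sandwich}

We define the chain in Section~\ref{s:worm} and prove Theorem~\ref{thm:main} in Sections~\ref{s:top} and~\ref{s:bottom}, assuming a claim about local times. Section~\ref{s:claim} derives that claim from a mixing estimate. Section~\ref{s:deduce} contains the proofs of Theorem~\ref{thm:regular}, Corollary~\ref{cor:near} and Proposition~\ref{prop:sharp}. Until then, we adopt the assumptions of Theorem~\ref{thm:main}, with $C$ sufficiently large, and write $q_e:=1-p_e$.

\subsection{The worm}\label{s:worm}

A \emph{site} is a pair $a=(v,\pm)$, where $v$ is a vertex of $H$. We say that $a$ lies \emph{over} $v$. Put $\mu_a:=\mu_v$ and $\chi(v,\pm):=\pm\one_v$, where $\one_v$ is a standard unit vector. Join $(u,-)$ to $(v,+)$ by an edge of weight $p_{uv}$ whenever $uv\in H$. Let $\Gamma$ be a component of the resulting double cover, and let $W$ be its set of sites.

If $H$ is bipartite, then $\Gamma$ is a copy of $H$ and we set $\nu:=1$. Otherwise $\Gamma$ is the whole cover, its random walk has eigenvalues $\pm\lambda_i$, and we set $\nu:=2$. In both cases each edge of $H$ has $\nu$ lifts in $\Gamma$, and
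\begin{equation}\label{eq:gap}
\sum_{xy\in\Gamma}p_{xy}\bigl(f(x)-f(y)\bigr)^2\geq\gamma\sum_{x\in W}\mu_xf(x)^2\qquad\text{whenever }\sum_{x\in W}\mu_xf(x)=0.
\end{equation}

Fix a root $o\in W$ and let
\[
\Omega:=\bigl\{(Y,a):\ Y\subseteq H,\ a\in W,\ \deg(Y)=\dvec+\chi(a)-\chi(o)\bigr\}.
\]
In particular, $(Y,o)\in\Omega$ exactly when $Y$ is a $\dvec$-factor. The \emph{worm} is the continuous-time Markov chain on $\Omega$ with the moves
\begin{equation}\label{eq:moves}
\begin{aligned}
(Y,(u,-))&\to(Y\cup uv,(v,+))&&\text{at rate $p_{uv}$, for $uv\in H\setminus Y$},\\
(Y,(u,+))&\to(Y\setminus uv,(v,-))&&\text{at rate $q_{uv}$, for $uv\in Y$}.
\end{aligned}
\end{equation}
It is reversible with respect to the weights $\prod_{e\in Y}p_e\prod_{e\in H\setminus Y}q_e$, so all its states are recurrent.

Let $\ell_a(t)$ be the time spent at the site $a$ up to time $t$. A \emph{round} starts at a state $(G,o)$ and ends at the first time $T$ with $\ell_o(T)=1$, almost surely in a state $(G',o)$. A finite reversible chain which is watched only while it is in a given subset is reversible for the restricted weights, as one sees by reversing each excursion. Therefore
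\begin{equation}\label{eq:stationary}
G\sim\G(H,\pvec\mid\dvec)\quad\text{implies}\quad G'\sim\G(H,\pvec\mid\dvec).
\end{equation}

Put $\eta:=\eps/20$. Call a round \emph{synchronised} if $|\ell_a(t)-\ell_o(t)|\leq\eta$ for all $a\in W$ and all $t\leq T$.

\begin{claim}\label{claim:sync}
For every initial $\dvec$-factor $G$, the round is synchronised with probability at least $1-8ne^{-\eta^2\delta/1000}$.
\end{claim}

We realise a round as follows. Give each site $a\in W$ its own axis $[0,\infty)$. If $a=(v,-)$, then for every edge $e\ni v$ place on this axis a Poisson process of \emph{on-marks} for $e$, of rate $p_e$. If $a=(v,+)$, place \emph{off-marks} for $e$ at rate $q_e$. These processes are independent of each other and of $G$.

A mark at position $x$ on the axis of $a$ is \emph{read} when $\ell_a$ reaches $x$. The worm then makes the move~\eqref{eq:moves} along $e$ if it is available, and does nothing otherwise. By the memoryless property, this generates the chain defined above. Whether or not a move is made, $e$ is present just after one of its on-marks is read, and absent just after one of its off-marks is read.

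In a synchronised round, a mark at position $x$ can only be read at a time $t$ with $|\ell_o(t)-x|\leq\eta$, and $\ell_a(T)\geq1-\eta$ for all $a$. Consequently:
\begin{itemize}
\item[(R1)] all marks in $[0,1-\eta)$ are read, and no mark beyond $1+\eta$ is read;
\item[(R2)] if marks at positions $x$ and $y>x+2\eta$ are both read, then the one at $x$ is read first, even if they lie on different axes.
\end{itemize}

\subsection{Top of the sandwich}\label{s:top}

Fix an edge $e$ and superimpose the axes. The positions of its on-marks and off-marks form independent Poisson processes of rates $\nu p_e$ and $\nu q_e$. Define two disjoint events in terms of these marks.
\begin{itemize}
\item[$\mathcal A_e$:] There is an on-mark in $[0,1+\eta]$ and, if $x$ is the position of the last one, there is no off-mark in $(x+2\eta,1-\eta)$.
\item[$\mathcal B_e$:] There is an off-mark in $[0,1-\eta)$ and, if $y$ is the position of the last one, there is no on-mark in $[y-2\eta,1+\eta]$.
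\end{itemize}
By (R1) and (R2), in a synchronised round from $G$ to $G'$,
\begin{equation}\label{eq:implications}
\mathcal B_e\text{ implies }e\notin G',\qquad\text{and}\qquad e\in G'\setminus G\text{ implies }\mathcal A_e.
\end{equation}
Indeed, the off-mark at $y$ in $\mathcal B_e$ is read after every on-mark that is read. If $e\in G'\setminus G$, then some on-mark is read, so $x$ exists, and an off-mark in $(x+2\eta,1-\eta)$ would be read after every on-mark that is read.

Writing $x=1+\eta-z$ and $y=1-\eta-z$ respectively, we obtain
\begin{align*}
\Pr(\mathcal A_e)&\leq\int_0^{1+\eta}\nu p_e\,e^{-\nu p_ez}\,e^{-\nu q_e(z-4\eta)}\,dz\leq p_e\,e^{8\eta}\bigl(1-e^{-\nu(1+\eta)}\bigr),\\
\Pr(\mathcal B_e)&\geq\int_0^{1-\eta}\nu q_e\,e^{-\nu q_ez}\,e^{-\nu p_e(z+4\eta)}\,dz\geq q_e\,e^{-8\eta}\bigl(1-e^{-\nu(1-\eta)}\bigr).
\end{align*}
The concavity of $1-e^{-z}$ gives
\begin{equation}\label{eq:odds}
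\frac{\Pr(\mathcal A_e)}{\Pr(\mathcal B_e)}\leq\frac{p_e}{q_e}\,e^{16\eta}\,\frac{1+\eta}{1-\eta}\leq e^{\eps}\,\frac{p_e}{q_e}.
\end{equation}
Since $q_e\geq1/3$ and $\eta\leq1/20$, we also have $\Pr(\mathcal B_e)\geq1/8$.

Now start from $G\sim\G(H,\pvec\mid\dvec)$ and perform $n$ rounds, using fresh marks in each. By~\eqref{eq:stationary} the distribution of $G$ is preserved. Alongside $G$ we update a graph $G^*$. After each round we put $e$ in $G^*$ if $\mathcal A_e$ occurred, remove it if $\mathcal B_e$ occurred, and otherwise leave it unchanged.

Each edge of $G^*$ follows a two-state Markov chain driven by its own marks. Start these chains independently from their stationary distributions. Then the edges of $G^*$ are independent at all times, and $\Pr(e\in G^*)\leq p_e^{[\eps]}$ by~\eqref{eq:odds}. By~\eqref{eq:implications}, a synchronised round preserves the statement ``$e\in G$ implies $e\in G^*$'', and makes it true if $\mathcal B_e$ occurs.

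\subsection{Bottom of the sandwich}\label{s:bottom}

Define $\mathcal A'_e$ and $\mathcal B'_e$ by interchanging on-marks and off-marks in $\mathcal A_e$ and $\mathcal B_e$. Update a graph $G_*$ by removing $e$ if $\mathcal A'_e$ occurs and inserting $e$ if $\mathcal B'_e$ occurs, again from independent stationary initial values.

The proofs of~\eqref{eq:implications} and~\eqref{eq:odds} are symmetric under complementation. Thus the edges of $G_*$ are independent with $\Pr(e\in G_*)\geq p_e^{[-\eps]}$, and a synchronised round preserves the statement ``$e\in G_*$ implies $e\in G$''. As $\mathcal B_e\subseteq\mathcal A'_e$, this statement is also made true whenever $\mathcal B_e$ occurs.

We conclude that $G_*\subseteq G\subseteq G^*$ after the last round, provided that all rounds are synchronised and each $\mathcal B_e$ occurs at least once. By Claim~\ref{claim:sync}, this fails with probability at most
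\[
8n^2e^{-\eta^2\delta/1000}+n^2(7/8)^n\leq e^{-c\eps^2\delta},
\]
where we used $C^2\log n\leq\eps^2\delta\leq n$. This proves Theorem~\ref{thm:main}, subject to the claim.\qed

\subsection{Proof of Claim~\ref{claim:sync}}\label{s:claim}

Define
\[
M:=\sum_{x\in W}\mu_x,\quad\pi(x):=\frac{\mu_x}M,\quad\zeta:=\xi+\frac2\delta,\quad\beta:=\frac\gamma{100},\quad\tau:=\Bigl\lceil\frac{5\log n}\beta\Bigr\rceil.
\]
By~\eqref{eq:hyp}, we have $\zeta\tau\leq1200\,\eps/C$. The \emph{lazy worm} is the discrete-time chain $(Y_k,a_k)_{k\geq0}$ on $\Omega$ which, at a site $a$, makes each move in~\eqref{eq:moves} with probability equal to its rate divided by $4\mu_a$, and otherwise stays where it is. Lemma~\ref{l:frozen}(i) below shows that this is well defined. The following theorem is proved in Section~\ref{s:walks}.

\begin{theorem}\label{thm:mix}
There are absolute constants $c_0,K_0>0$ such that, if $\zeta\tau\leq c_0$, then for every initial state $\omega\in\Omega$ and every $z\in W$,
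\[
\text{\rm(a)}\ \ \sum_{k\leq\tau}\Pr_\omega(a_k=z)\leq\frac{20\mu_z}\delta,\qquad\qquad
\text{\rm(b)}\ \ \bigl|\Pr_\omega(a_\tau=z)-\pi(z)\bigr|\leq K_0\zeta\tau\,\pi(z).
\]
\end{theorem}

Put $\eta_0:=\eta/10\leq1/200$. For large $C$ the theorem applies and $K_0\zeta\tau\leq\eta_0$. Fix $z\in W$ and define
\[
U(\omega):=\frac1{4\mu_z}\sum_{k<\tau}\Pr_\omega(a_k=z)\in[0,5/\delta].
\]
Let $\mathcal P$ be the transition matrix of the lazy worm. At a state $\omega=(Y,a)$, the generator of the continuous-time worm is $\mathcal L=4\mu_a(\mathcal P-I)$. The sum defining $U$ telescopes, giving
\[
\mathcal LU(\omega)=\frac{\mu_a}{\mu_z}\bigl(\Pr_\omega(a_\tau=z)-1_{a=z}\bigr)=(1+\varphi(\omega))\,\pi(a)-1_{a=z},\qquad|\varphi|\leq\eta_0.
\]

Let $\vartheta:=\pm\eta_0\delta/10$ and $g:=1+\vartheta U$. Then $|g-1|\leq\eta_0/2$ and $|1/g-1|\leq\eta_0$. Let $\omega(t)$ be the state of the continuous-time worm and $a(t)$ its site. For any positive function $g$ on a finite chain, the process
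\[
\frac{g(\omega(t))}{g(\omega(0))}\exp\biggl(-\int_0^t\frac{\mathcal Lg}{g}(\omega(s))\,ds\biggr)
\]
is a positive martingale of mean $1$. By the maximal inequality, with probability at least $1-2e^{-\eta_0^2\delta/10}$ we have
\[
\vartheta\int_0^t\frac{1_{a(s)=z}-(1+\varphi(\omega(s)))\,\pi(a(s))}{g(\omega(s))}\,ds\leq|\vartheta|\,\eta_0\qquad\text{for all }t\geq0.
\]

Write $S(t):=\int_0^t\pi(a(s))\,ds$, and take a union bound over both signs and the at most $2n$ sites. With the probability stated in the claim, for all $z$ and $t$,
\[
(1-\eta_0)\ell_z(t)-(1+\eta_0)^2S(t)\leq\eta_0,\qquad(1-\eta_0)^2S(t)-(1+\eta_0)\ell_z(t)\leq\eta_0.
\]
For $t\leq T$, the second inequality with $z=o$ gives $S(t)\leq1.1$. The two inequalities then give $|\ell_z(t)-S(t)|\leq5\eta_0$ for every $z$. Hence $|\ell_z(t)-\ell_o(t)|\leq\eta$, as required.\qed

\subsection{Proofs of Theorem~\ref{thm:regular}, Corollary~\ref{cor:near} and Proposition~\ref{prop:sharp}}\label{s:deduce}

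\begin{proof}[Proof of Theorem~\ref{thm:regular}]
By complementation we may assume $d\leq D/2$. Apply Theorem~\ref{thm:main} with $p_e=d/D$, $\delta=d$, $\xi=0$, and $\eps$ equal to the left side of~\eqref{eq:hyp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:near}]
We may assume that $p:=d/(n-1)\leq1/2$, that $\xi\leq1/200$ and that $n\geq4$. We first find $\xvec\in\mathbb R^n$ with $\norm\xvec_\infty\leq5\xi$ such that the probabilities $p_{uv}:=p^{[x_u+x_v]}$ have $\mu_v=d_v$ for all $v$.

By Taylor's theorem, $|p^{[t]}-p-p(1-p)t|\leq p(1-p)t^2$ for $|t|\leq1/2$. So, on the cube $\norm\xvec_\infty\leq5\xi$, the equations $\mu_v=d_v$ take the form
\[
Q\xvec=\boldsymbol b-\Psi(\xvec),\qquad Q:=\frac{(n-2)I+J}{n-1},\qquad b_v:=\frac{d_v-d}{d(1-p)}.
\]
Here $J$ is the all-ones matrix, $\norm{\boldsymbol b}_\infty\leq2\xi$, and $\Psi$ is continuous with $\norm{\Psi(\xvec)}_\infty\leq100\xi^2$. The matrix $Q^{-1}=\frac{n-1}{n-2}\bigl(I-\frac J{2n-2}\bigr)$ has absolute row sums at most $2$. Hence $\xvec\mapsto Q^{-1}(\boldsymbol b-\Psi(\xvec))$ maps the cube into itself, and Brouwer's theorem gives a solution.

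For these probabilities, $\G(K_n,\pvec\mid\dvec)=\F(K_n,\dvec)$ and $e^{-1/20}\leq p_{uv}/p\leq e^{1/20}$. Any two rows of the transition matrix $(p_{uv}/\mu_u)$ have common mass at least $e^{-1/10}\frac{n-2}{n-1}\geq\frac12$, so $\gamma(K_n,\pvec)\geq\frac12$. The expected degrees are exact, so Theorem~\ref{thm:main} gives an $(\eps/2)$-sandwich at $\pvec$. As $|x_u+x_v|\leq10\xi\leq\eps/2$, this yields an $\eps$-sandwich at $p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
(a) Let $t:=\frac1{30}\sqrt{d\log n}$. We may assume $p_*D=d-t$. The larger side $V'$ of a maximum cut of $H$ has at least $n/2$ vertices, each with at least $D/2$ neighbours outside $V'$. By the inequalities of Chebyshev and Markov, with probability $1-o(1)$ at least $n/4$ of them have a degree inside $V'$ which is at least its mean minus $t$.

The degrees of these vertices to the outside of $V'$ are independent binomial variables, with means $m\in[d/4,d]$. We use the lower bound $\Pr(X\geq(1+x)m)\geq e^{-9x^2m}$, valid for success probability at most $1/2$, $x\leq1/2$ and $x^2m\geq3$; see~\cite{KY}. It shows that each of these degrees exceeds its mean by at least $3t$ with probability at least $n^{-1/2}$. So, with probability $1-o(1)$, some vertex has degree at least $d+t$.

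(b) Take a cubic bipartite expander $X$ on $2L$ vertices, so $\gamma(X)\geq\gamma_0$ for an absolute constant $\gamma_0>0$. Let $k:=\lceil K''\log L\rceil$ and $m:=2d-3k\geq k$, where $K''$ is large in terms of $K$, and $K'$ is large in terms of $K''$. Replace each vertex of $X$ by an independent set of size $k$ and each edge by $K_{k,k}$, and take the Cartesian product with $K_{m,m}$. This gives a bipartite $2d$-regular graph on $n=4mkL\leq L^3$ vertices. Its second adjacency eigenvalue is at most $2d-k\gamma_0$.

Fix a vertex $x_0$ of $X$. For a vertex $w$ of the product, let $j(w)$ be the distance in $X$ from $x_0$ to the projection of $w$. Its maximum value $r$ is at least $\log L$. Choose edges $uv$ and $u'v'$ with $j(u)=j(v)=0$, $j(u')=j(v')=r$, and $u,u'$ in the same colour class. Replace them by $uv'$ and $u'v$ to obtain $H$. The eigenvalues change by at most $2$, so $2d\,\gamma(H)\geq k\gamma_0-2\geq2K\log n$.

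Put $x_w:=\pm j(w)/(2r)$, with the sign given by the colour class of $w$, and let $p_{ww'}:=(1/2)^{[x_w+x_{w'}]}\in[1/3,2/3]$. Comparing the two sides of~\eqref{eq:gap} for these weights and for constant weights gives $\gamma(H,\pvec)\geq\gamma(H)/2$. Also $|\mu_w-d|\leq k/r+1\leq K'-1$. By the integrality of bipartite flows, $H$ has a subgraph with degrees satisfying $|d_w-\mu_w|\leq1$. Theorem~\ref{thm:main} applies to $\F(H,\dvec)=\G(H,\pvec\mid\dvec)$ with $\xi=1/\delta$ and $\eps=0.1$. One of the two new edges has $p_e=(1/2)^{[-1/2]}$, so it appears with probability at most $(1/2)^{[-0.4]}+o(1)<0.45$.
\end{proof}

\section{Alternating walks}\label{s:walks}

This section is devoted to Theorem~\ref{thm:mix}. We first study the walk in a fixed graph $Y$, then bound the effect of the edges that the worm changes, and finally combine the two by induction. The assumption $\zeta\tau\leq c_0$ implies that
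\begin{equation}\label{eq:small}
\zeta/\beta,\quad\tau/\delta\quad\text{and}\quad1/(\beta\delta)\quad\text{are all at most }c_0.
\end{equation}
We take $c_0$ as small as needed.

For a row vector $r$ indexed by $W$, let $\norm r^2:=\sum_xr(x)^2/\mu_x$. Call $r$ \emph{balanced} if $\sum_xr(x)=0$. The balanced vectors are those orthogonal to $\pi$, so
\begin{equation}\label{eq:projection}
\Bigl\lVert r-\Bigl(\sum\nolimits_xr(x)\Bigr)\pi\Bigr\rVert\leq\norm r.
\end{equation}
Let $\hat r(y)$ be the sum of $r$ over the sites of $W$ that lie over the same vertex as $y$. There are at most two of them, so $\hat\pi\leq2\pi$ and $\norm{\hat r}\leq2\norm r$.

\subsection{Fixed $Y$}

For $(Y,a)\in\Omega$, define a matrix $A_Y$ indexed by $W$ whose nonzero entries are
\[
A_Y((u,-),(v,+)):=p_{uv}\ \ (uv\in H\setminus Y),\qquad A_Y((u,+),(v,-)):=q_{uv}\ \ (uv\in Y).
\]
Let $N_Y(x,y):=A_Y(x,y)/(4\mu_x)$, and let $P_Y$ be the matrix with off-diagonal part $N_Y$ and row sums $1$. From the state $(Y,a)$, the next site of the lazy worm has distribution $P_Y(a,\cdot)$.

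\begin{lemma}\label{l:frozen}
For every $(Y,a)\in\Omega$, the matrices $P=P_Y$ and $N=N_Y$ satisfy:
\begin{itemize}
\item[\rm(i)] $1/2\leq P(x,x)\leq15/16$ and $N(x,y)\leq1/(4\delta)$ for all $x,y$;
\item[\rm(ii)] $|\pi P-\pi|\leq\zeta\pi$ and $\pi N\leq\pi$;
\item[\rm(iii)] $\norm{rP}\leq(1-2\beta)\norm r$ for every balanced $r$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\kappa_v^+$ be the sum of $q_e$ over the edges of $Y$ at $v$, and let $\kappa_v^-$ be the sum of $p_e$ over the edges of $H\setminus Y$ at $v$. At the site $(v,\pm)$, the matrix $A_Y$ has row sum $\kappa_v^\pm$ and column sum $\kappa_v^\mp$. Moreover,
\[
|\kappa_v^+-\kappa_v^-|=|\deg_Y(v)-\mu_v|\leq\xi\mu_v+2\leq\zeta\mu_v.
\]
We also have $\kappa_v^-\leq\mu_v$ and $\kappa_v^+\geq\deg_Y(v)/3\geq(1-\zeta)\mu_v/3$. Thus $\mu_v/4\leq\kappa_v^\pm\leq2\mu_v$, and (i) and (ii) follow.

For (iii), let $f$ satisfy $\sum\mu_xf(x)=0$ and $\sum\mu_xf(x)^2=1$. The variance of $f$ under $P(x,\cdot)$ is at least $P(x,x)\sum_yN(x,y)(f(x)-f(y))^2$. Each edge $xy$ of $\Gamma$ contributes to $A_Y$ in exactly one direction, with an entry at least $\min\{p_{xy},q_{xy}\}\geq p_{xy}/2$. By (i), (ii), \eqref{eq:gap} and~\eqref{eq:small},
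\begin{align*}
\sum_x\mu_x(Pf)(x)^2&\leq\sum_x\mu_xP(f^2)(x)-\frac18\sum_{x,y}A_Y(x,y)\bigl(f(x)-f(y)\bigr)^2\\
&\leq1+\zeta-\gamma/16\leq(1-2\beta)^2.
\end{align*}
If $r$ is balanced and $rP\neq0$, take $f(x):=(rP)(x)/(\mu_x\norm{rP})$. The Cauchy--Schwarz inequality then gives $\norm{rP}=rPf\leq(1-2\beta)\norm r$.
\end{proof}

\subsection{Changing $Y$}

Define
\[
h_k:=\max_{\omega\in\Omega,\ z\in W}\frac{\Pr_\omega(a_k=z)}{\mu_z}.
\]
Lemma~\ref{l:frozen}(i) gives $\Pr_\omega(a_{k+1}=z)\leq\frac{15}{16}\Pr_\omega(a_k=z)+\frac1{4\delta}$. Hence $\Pr_\omega(a_k=z)\leq(15/16)^k+4/\delta$. Since $\tau+1\leq\delta$, we obtain
\begin{equation}\label{eq:green}
\sum_{k\leq\tau}h_k\leq20/\delta,
\end{equation}
which proves Theorem~\ref{thm:mix}(a).

Given an initial state $\omega=(Y,a)$, let $\rho_k$ be the distribution of $a_k$, regarded as a row vector. Put $P:=P_Y$, $N:=N_Y$ and $\Delta_k:=\rho_{k+1}-\rho_kP$. The vector $\Delta_k$ is balanced.

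\begin{lemma}\label{l:error}
We have $\displaystyle|\Delta_k|\leq\frac12\sum_{s=0}^{k-1}h_{k-1-s}\,(\hat\rho_s+\hat\rho_{s+1})$.
\end{lemma}

\begin{proof}
For each site $y$,
\[
\Delta_k(y)=\E\bigl[P_{Y_k}(a_k,y)-P_{Y_0}(a_k,y)\bigr]=\sum_{s=0}^{k-1}\E\bigl[(P_{Y_{s+1}}-P_{Y_s})(a_k,y)\bigr].
\]
Column $y$ of $P_{Y_{s+1}}-P_{Y_s}$ vanishes unless this step changes an edge $e$ and $y$ lies over an end of $e$. In that case $y$ lies over the same vertex as $a_s$ or $a_{s+1}$, which has probability at most $\hat\rho_s(y)+\hat\rho_{s+1}(y)$. The column can then be nonzero in only two rows $x$, namely $y$ and the other end of the lift of $e$ at $y$. These entries have absolute value at most $1/(4\mu_x)$. Given the history up to time $s+1$, the probability that $a_k=x$ is at most $\mu_xh_{k-1-s}$. The bound follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mix}(b)}

Put $\alpha:=31/32$, $\lambda:=1-\beta\geq0.99$ and $\psi_k:=\alpha^k+\lambda^k/\delta$. Then $P(x,x)\leq\alpha^2$ and $\psi_{k+1}\geq\alpha\psi_k$. For $k\leq\tau\leq\delta$, summing geometric series gives
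\begin{equation}\label{eq:conv}
\sum_{i+j=k}\psi_i\lambda^j=O(\lambda^k),\qquad\sum_{i+j=k}\psi_i\alpha^{2j}=O(\psi_k),\qquad\sum_{i+j=k}\psi_i\psi_j=O(\tau\psi_k).
\end{equation}

Let $K_1$ be a large absolute constant and take $c_0\leq1/K_1$. None of the implied constants below depends on $K_1$. We prove the following two statements together, by induction on $k\leq\tau$.
\begin{itemize}
\item[(I)] For every initial state $(Y,a)$, writing $\theta:=P(a,a)$, we have
\[
\rho_k=\pi+f_k+r_k+\theta^k(\one_a-\pi),
\]
where $f_k$ and $r_k$ are balanced, $|f_k|\leq K_1\zeta k\,\pi$ and $\norm{r_k}\leq200(\lambda^k-\alpha^k)/\delta$.
\item[(II)] $h_k\leq10^4\,(1/M+\psi_k/\delta)$.
\end{itemize}
Both hold for $k=0$, with $f_0=r_0=0$. Assume that they hold up to some $k<\tau$. For $s\leq k$, define
\[
g_s:=|r_s|+\alpha^{2s}\one_a,\qquad h'_s:=\min\{h_s,\,10^4\psi_s/\delta\}.
\]
Then
\begin{equation}\label{eq:split}
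\rho_s\leq2\pi+g_s,\qquad\norm{g_s}\leq\frac{200\lambda^s}\delta+\frac{\alpha^{2s}}{\sqrt\delta},\qquad h_s\leq\frac{10^4}M+h'_s.
\end{equation}

\smallskip\noindent\emph{Splitting the error.}
We have $\hat\rho_j\leq2Mh_j\pi$ by the definition of $h_j$. Together with~\eqref{eq:split}, this gives, for $i,j\leq k$,
\[
h_i\hat\rho_j\leq\frac{10^4}M\hat\rho_j+h'_i(4\pi+\hat g_j)\leq(2\cdot10^4h_j+4h_i)\,\pi+h'_i\hat g_j.
\]
By Lemma~\ref{l:error} and~\eqref{eq:green},
\[
|\Delta_k|\leq O(1/\delta)\,\pi+u,\qquad\text{where }u:=\frac12\sum_{s=0}^{k-1}h'_{k-1-s}(\hat g_s+\hat g_{s+1}).
\]
By \eqref{eq:split}, \eqref{eq:conv} and~\eqref{eq:small},
\[
\norm u=O\bigl(\lambda^k\delta^{-2}+\psi_k\delta^{-3/2}\bigr)\leq(\beta\lambda^k+\alpha^k)/\delta.
\]
Write $\Delta_k=\Delta'+\Delta''$ with $|\Delta'|\leq O(1/\delta)\pi$ and $|\Delta''|\leq u$. The coordinates of $\Delta'$ have sum $m=O(1/\delta)$, and those of $\Delta''$ have sum $-m$. Replace the two vectors by $\Delta'-m\pi$ and $\Delta''+m\pi$. Both are now balanced and, by~\eqref{eq:projection},
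\begin{equation}\label{eq:deltas}
|\Delta'|\leq O(\zeta)\,\pi,\qquad\norm{\Delta''}\leq(\beta\lambda^k+\alpha^k)/\delta.
\end{equation}

\smallskip\noindent\emph{Statement (I).}
Since $\one_aP=\theta\one_a+N(a,\cdot)$, the vector $\rho_{k+1}=\rho_kP+\Delta_k$ has the required form, with the balanced vectors
\begin{align*}
f_{k+1}&:=f_kP+(1-\theta^k)(\pi P-\pi)+\Delta',\\
r_{k+1}&:=r_kP+\theta^k\bigl(N(a,\cdot)-(1-\theta)\pi\bigr)+\Delta''.
\end{align*}
By Lemma~\ref{l:frozen}(ii), \eqref{eq:deltas} and $K_1\zeta k\leq1$, for large $K_1$ we have
\[
|f_{k+1}|\leq\bigl(K_1\zeta k(1+\zeta)+O(\zeta)\bigr)\pi\leq K_1\zeta(k+1)\,\pi.
\]
Lemma~\ref{l:frozen}(i) gives $\norm{N(a,\cdot)}\leq1/\delta$. By Lemma~\ref{l:frozen}(iii), \eqref{eq:projection} and~\eqref{eq:deltas},
\[
\delta\norm{r_{k+1}}\leq200(1-2\beta)(\lambda^k-\alpha^k)+\beta\lambda^k+2\alpha^k\leq200(\lambda^{k+1}-\alpha^{k+1}),
\]
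where the last step uses $1-2\beta-\alpha\geq0.01$.

\smallskip\noindent\emph{Statement (II).}
For every initial state and every site $y$,
\begin{equation}\label{eq:laststep}
\rho_{k+1}(y)\leq\alpha^2\rho_k(y)+(\rho_kN)(y)+|\Delta_k(y)|.
\end{equation}
Lemma~\ref{l:frozen} gives $\sum_x\mu_xN(x,y)^2\leq\mu_y/\delta\leq(\mu_y/\delta)^2$, so $(|r_k|N)(y)\leq\norm{r_k}\,\mu_y/\delta$. Also $N(a,y)\leq\mu_y/\delta^2$. By~\eqref{eq:split},
\[
(\rho_kN)(y)/\mu_y\leq2/M+200\psi_k/\delta.
\]
Next, $h_ih_j\leq10^4(h_i+h_j)/M+h'_ih'_j$ for $i,j\leq k$. So Lemma~\ref{l:error}, \eqref{eq:green}, \eqref{eq:conv} and~\eqref{eq:small} give
\[
\frac{|\Delta_k(y)|}{\mu_y}\leq\sum_{s=0}^{k-1}h_{k-1-s}(h_s+h_{s+1})=O\Bigl(\frac1{M\delta}+\frac{\tau\psi_k}{\delta^2}\Bigr)\leq\frac1M+\frac{\psi_k}\delta.
\]
Substituting into~\eqref{eq:laststep} and using $10^4\alpha^2+201\leq10^4\alpha$, we find that
\[
h_{k+1}\leq10^4\alpha\,(1/M+\psi_k/\delta)\leq10^4\,(1/M+\psi_{k+1}/\delta).
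\]
This completes the induction.

\smallskip
Finally, take $k=\tau$ in (I). We have $\theta^\tau\leq\lambda^\tau\leq n^{-5}$ and $|r_\tau(z)|\leq\sqrt n\,\norm{r_\tau}\leq n^{-4}$, whereas $\zeta\pi(z)\geq2/M\geq n^{-2}$. Thus (b) holds with $K_0:=K_1+2$.\qed

\section{Arbitrary hosts}

Here we prove Theorems~\ref{thm:any} and~\ref{thm:transitive} by resampling the factor inside expanding subgraphs. Let $G\sim\F(H,\dvec)$, $p_e:=\Pr(e\in G)$ and $\eps\in(0,1]$. Put
\[
\xi:=c_1\eps/\log^3n,\qquad\Lambda:=C_1\xi^{-2}\log n,
\]
where $c_1$ is a small and $C_1$ a large absolute constant.

Call a subgraph $B\subseteq H$ \emph{good} if the following holds with probability at least $1-n^{-13}$ over $G\setminus B$: the conditional distribution of $G\cap B$ has an $\eps$-sandwich at $(p_e)_{e\in B}$ with failure probability $n^{-13}$. This notion is unchanged if $G$ is replaced by $H\setminus G$, which is also a uniformly random factor.

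\begin{lemma}\label{l:good}
Let $0<p\leq1/2$. Every set of at least $6n\Lambda/p$ edges, all satisfying $p\leq p_e\leq(1+\xi)p$, contains a nonempty good subgraph.
\end{lemma}

\begin{proof}
By Lemma~\ref{A:expander}, the set contains a connected bipartite graph $B$ with minimum degree at least $\Lambda/p$ and $\gamma(B)\geq1/(50\log^2n)$. By Lemma~\ref{A:star}, with probability at least $1-2ne^{-\xi^2\Lambda/6}\geq1-n^{-13}$,
\[
|\deg_{G\cap B}(v)-p\deg_B(v)|\leq3\xi p\deg_B(v)\qquad\text{for all vertices $v$ of $B$}.
\]
These degrees are determined by $G\setminus B$. Given $G\setminus B$, the graph $G\cap B$ is a uniformly random factor of $B$ with these degrees.

Apply Theorem~\ref{thm:main} to $B$ with constant probability $p$, with $\delta\geq\Lambda$, and with $3\xi$ and $\eps/2$ in place of $\xi$ and $\eps$. Our choice of $c_1$ and $C_1$ ensures~\eqref{eq:hyp} and gives failure probability at most $n^{-13}$. Since $p\leq p_e\leq p^{[\eps/2]}$, an $(\eps/2)$-sandwich at $p$ yields an $\eps$-sandwich at $(p_e)_{e\in B}$.
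\end{proof}

\begin{lemma}\label{l:glue}
If $E$ is a union of good subgraphs, not necessarily disjoint, then $G\cap E$ has an $\eps$-sandwich at $(p_e)_{e\in E}$ with failure probability $n^{-10}$.
\end{lemma}

\begin{proof}
Write $E=B_1\cup\dots\cup B_m$, where the $B_i$ are good and $m\leq n^2$. For $i=1,\dots,m$ in turn, keep $G\setminus B_i$ and resample $G\cap B_i$ from its conditional distribution. This preserves the distribution of $G$. Together with the new $G\cap B_i$, sample lower and upper graphs $L_i,U_i\subseteq B_i$ from the conditional sandwich. If $G\setminus B_i$ is exceptional, sample them independently from the same two product distributions.

The distribution of $U_i$ given all earlier steps is a fixed product distribution. Hence $U_1,\dots,U_m$ are independent, and likewise $L_1,\dots,L_m$. For each $e\in E$, take the last $i$ with $e\in B_i$, and give $e$ the same status in $G_*$ as in $L_i$, and the same status in $G^*$ as in $U_i$. Then $G_*$ and $G^*$ have the required distributions. The final graph $G$ satisfies $G_*\subseteq G\cap E\subseteq G^*$ unless some step fails, which has probability at most $2mn^{-13}\leq n^{-10}$.
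\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:any}]
Partition the edges with $1/n\leq p_e\leq1/2$ into $O(\xi^{-1}\log n)$ classes, each of the form $p\leq p_e<(1+\xi)p$. From each class, remove good subgraphs for as long as Lemma~\ref{l:good} applies. The remaining edges of the class satisfy $\sum p_e\leq12n\Lambda$. The edges with $p_e<1/n$ satisfy $\sum p_e\leq n$. Treat the edges with $p_e>1/2$ in the same way, using $H\setminus G$.

Let $E_0$ consist of all edges that were not removed. Then
\[
\sum_{e\in E_0}p_e(1-p_e)=O(n\Lambda\xi^{-1}\log n)=O(\eps^{-3}n\log^{11}n),
\]
and Lemma~\ref{l:glue} applies to $H\setminus E_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transitive}]
We may assume $d\leq D/2$. By symmetry, $p_e=p:=d/D$ for every edge. For large $C$ we have $d\geq12\Lambda$, so $H$ has $nD/2\geq6n\Lambda/p$ edges. Lemma~\ref{l:good} gives a nonempty good subgraph. Its images under the automorphisms of $H$ are good and cover $H$, so Lemma~\ref{l:glue} completes the proof.
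\end{proof}

\section{Appendix}

The two lemmas below adapt known arguments. The first uses the density maximisation method for finding expanders; see Koml\'os and Szemer\'edi~\cite{KS} and Tomon~\cite{Tomon}.

\begin{lemma}\label{A:expander}
Let $k\geq2$. A graph with $n$ vertices and at least $6nk$ edges has a connected bipartite subgraph $B$ with minimum degree at least $k$ and $\gamma(B)\geq1/(50\log^2n)$.
\end{lemma}

\begin{proof}
Pass to a bipartite subgraph with at least $3nk$ edges, and let $t:=1/\log n\leq1$. Among its subgraphs choose $B$, with $m$ edges and $b$ vertices, to maximise $m/b^{1+t}$. Then $m/b\geq3k/n^t\geq k$. Deleting a vertex leaves at most $m(1-1/b)$ edges, so all degrees are at least $k$.

Let $S$ be a set of $sb$ vertices of $B$, where $0<s\leq1/2$. By maximality, $S$ spans at most $ms^{1+t}$ edges and its complement spans at most $m(1-s)$ edges. So the number $\partial S$ of edges leaving $S$ satisfies
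\[
\partial S\geq ms(1-2^{-t})\geq tms/2.
\]
The degrees in $S$ therefore sum to at most $2ms+\partial S\leq5\,\partial S/t$. Thus $B$ has conductance $\Phi\geq t/5$, and Cheeger's inequality $1-\lambda_2\geq\Phi^2/2$ gives the result.
\end{proof}

The second lemma rests on the half-plane property of degree generating polynomials; see Wagner~\cite{Wagner}. The passage to a homogeneous part follows the treatment of matchings by Alimohammadi, Anari, Shiragur and Vuong~\cite{AASV}.

\begin{lemma}\label{A:star}
Let $G\sim\F(H,\dvec)$, let $T$ be a set of edges at a vertex $v$, and let $X:=|G\cap T|$. For $0<\xi\leq1$,
\[
\Pr\bigl(|X-\E X|\geq\xi\E X\bigr)\leq2e^{-\xi^2\E X/6}.
\]
\end{lemma}

\begin{proof}
Call a polynomial \emph{stable} if it does not vanish when all its variables have positive real part. By the theorems of Gauss--Lucas and Hurwitz, differentiating a stable polynomial, or setting a variable to $0$, gives a stable polynomial or zero. The polynomial
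\[
\prod_{uw\in H-v}(1+x_ux_w)\prod_{vw\in T}(1+yx_w)\prod_{vw\in H\setminus T}(1+y'x_w)
\]
is stable. Hence so is its coefficient $Q(y,y')$ of $\prod_{w\neq v}x_w^{d_w}$, which is nonzero because $H$ has a $\dvec$-factor.

Since degree sums are even, $Q=Q_0+\dots+Q_r$, where $Q_j$ is homogeneous of degree $m+2j$ for some fixed $m$, and $Q_0,Q_r\neq0$. Both $Q_0$ and $Q_r$ are limits of rescalings of $Q$, so they are stable. For the index $j$ with $m+2j=d_v$, the polynomial $Q_j(y,1)$ is a positive multiple of $\E y^X$.

Fix $y\neq0$ with argument $\phi\in[0,\pi/2)$, and let $R(s):=\sum_jQ_j(y,1)s^j$. This polynomial has degree $r$, and $R(0)\neq0$. For $-\pi/2<\arg t<\pi/2-\phi$ we have $t^mR(t^2)=Q(ty,t)\neq0$. So all zeros of $R$ have argument in $[\pi-2\phi,\pi]$, and their convex hull avoids $0$. By the Gauss--Lucas theorem, none of the first $r$ derivatives of $R$ vanishes at $0$. That is, $Q_j(y,1)\neq0$ for every $j$.

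By conjugation, $\E y^X$ has no zero with positive real part. It is therefore a product of linear and quadratic polynomials with nonnegative coefficients, so $X$ is distributed as a sum of independent variables with values in $\{0,1,2\}$. The Chernoff bound applied to $X/2$ gives the result.
\end{proof}

\begin{thebibliography}{99}
\itemsep=0pt

\bibitem{AASV} Y.~Alimohammadi, N.~Anari, K.~Shiragur and T.-D.~Vuong, Fractionally log-concave and sector-stable polynomials: counting planar matchings and more, arXiv:2102.02708.

\bibitem{BIM} N.~Behague, D.~Il'kovi\v{c} and R.~Montgomery, A proof of the Kim--Vu sandwich conjecture, arXiv:2510.20765.

\bibitem{DFRS} A.~Dudek, A.~Frieze, A.~Ruci\'nski and M.~\v{S}ileikis, Embedding the Erd\H{o}s--R\'enyi hypergraph into the random regular hypergraph and Hamiltonicity, \textit{J. Combin. Theory Ser. B} \textbf{122} (2017).

\bibitem{ENO} F.~Ebrahimnejad, A.~Nagda and S.~Oveis Gharan, Counting and sampling perfect matchings in regular expanding non-bipartite graphs, arXiv:2103.08683.

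\bibitem{GIM1} P.~Gao, M.~Isaev and B.~D.~McKay, Sandwiching random regular graphs between binomial random graphs, arXiv:1906.02886.

\bibitem{GIM2} P.~Gao, M.~Isaev and B.~D.~McKay, Kim--Vu's sandwich conjecture is true for $d\gg\log^4n$, arXiv:2011.09449.

\bibitem{GO} P.~Gao and Y.~Ohapkin, Embedding theorems for random graphs with specified degrees, arXiv:2302.09729.

\bibitem{IM} M.~Isaev and B.~D.~McKay, Asymptotic enumeration of graph factors by cumulant expansion, arXiv:2508.18731.

\bibitem{JS} M.~Jerrum and A.~Sinclair, Approximating the permanent, \textit{SIAM J. Comput.} \textbf{18} (1989).

\bibitem{KV} J.~H.~Kim and V.~H.~Vu, Sandwiching random graphs: universality between random graph models, \textit{Adv. Math.} \textbf{188} (2004).

\bibitem{KY} P.~Klein and N.~E.~Young, On the number of iterations for Dantzig--Wolfe optimization and packing-covering approximation algorithms, \textit{SIAM J. Comput.} \textbf{44} (2015).

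\bibitem{KRRS} T.~Klimo\v{s}ov\'a, C.~Reiher, A.~Ruci\'nski and M.~\v{S}ileikis, Sandwiching biregular random graphs, arXiv:2010.15751.

\bibitem{KS} J.~Koml\'os and E.~Szemer\'edi, Topological cliques in graphs, \textit{Combin. Probab. Comput.} \textbf{3} (1994).

\bibitem{PS} N.~Prokof'ev and B.~Svistunov, Worm algorithms for classical statistical models, \textit{Phys. Rev. Lett.} \textbf{87} (2001).

\bibitem{Tomon} I.~Tomon, Robust (rainbow) subdivisions and simplicial cycles, \textit{Adv. Comb.} (2024).

\bibitem{Wagner} D.~G.~Wagner, Weighted enumeration of spanning subgraphs with degree constraints, \textit{J. Combin. Theory Ser. B} \textbf{99} (2009).

\bibitem{WZ} P.~Winkler and D.~Zuckerman, Multiple cover time, \textit{Random Structures Algorithms} \textbf{9} (1996).

\end{thebibliography}

\end{document}
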